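\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\an}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\IC}{\operatorname{IC}}

\begin{document}

\title[Global projectivity of resolutions]{On the global projectivity of resolutions\\ of complex analytic spaces}
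\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hironaka's resolution of a complex analytic space is projective over each compact set. We show that in general no resolution is projective over the whole space. More precisely, we exhibit a normal hypersurface of $\C^4$ that is not the image of any complex manifold under a projective morphism. Its real part cannot be desingularized by blowing up a coherent ideal. The obstruction also applies to algebraic varieties: although each of them is resolved by blowing up one ideal, no such ideal can be chosen compatibly with \'etale maps (in dimension $3$) or with open immersions (in dimension $4$). On the positive side, each normal space has a resolution that is a locally stationary limit of normalized blow-ups of global ideals and carries a relatively ample $\Q$-divisor. Consequently, each Stein space has a complete K\"ahler resolution.
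\end{abstract}

\maketitle

\section{Introduction}\label{s1}

In this paper we study to what extent the singularities of a non-compact analytic space can be resolved by one global operation. For a complex algebraic variety, both normalization and resolution are of this kind. The first is an integral closure, and the second can be obtained by blowing up a single sheaf of ideals \cite[Main Theorem I]{h}.

For a Stein space $X$ the first statement breaks down. By an example of Hayes and Pourcin, the integral closure of $\an(X)$ may be smaller than the ring of holomorphic functions on the normalization. Acquistapace, Broglia and Fernando \cite{abf} proved that the latter ring is nevertheless recovered from the former as an inverse limit over the compact subsets of $X$.

We consider the corresponding question for resolution. Each reduced complex analytic space has a resolution \cite{ahv,bm,w}, which is projective over each compact set \cite[Thm.~45]{k}. In the compact case the successive blow-ups can be merged into one, see \cite{gm}. Arguments that need a relatively ample line bundle are therefore carried out after shrinking the base, as in \cite{f}. \emph{Does each analytic space have some resolution that is globally projective?}

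It is easy to produce particular resolutions that are not projective, or spaces that require infinitely many blow-ups with smooth centers. Neither answers the question, because we are free to change the resolution and a coherent ideal may be arbitrarily complicated at infinity. We have not found an answer in the literature. Our main result shows that it is negative, even for alterations.

\begin{thm}[A space without projective resolution]\label{main}
Let $q(t):=\prod_{j\geq1}(1-t^4/j^4)^j$ and consider the normal Stein threefold
$$
X:=\{(x,y,z,t)\in\C^4:\ y^2z=(x+z)(x^2-q(t)z^2)\}.
$$
If $\pi:Y\to X$ is a surjective projective morphism of complex analytic spaces, then $Y$ has a singular point over $(0,0,0,j)$ for all but finitely many integers $j\geq1$. In particular, $X$ has no projective resolution and no projective alteration by a manifold.
\end{thm}

The equation of $X$ is real, and the singular points can be found in the real part.

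\begin{thm}[Real analytic case]\label{real}
Let $X_\R\subset\R^4$ be the $C$-analytic space defined by the same equation. The blow-up of $X_\R$ along any coherent sheaf of ideals with non-zero stalks has a singular real point.
\end{thm}

Theorem \ref{main} has consequences in algebraic geometry. The ideal that resolves a variety in Hironaka's theorem depends on choices, and it is natural to look for a canonical one, or for a canonical sheaf to blow up. The higher Nash blow-ups were proposed with the aim of resolving in one step \cite{y}, and Toh-Yama showed that they do not \cite{ty}. Our next result excludes every local construction of a polarized resolution.

\begin{thm}[No local one-step resolution]\label{local}
Let us work with algebraic varieties over $\C$.
\begin{itemize}
\item[(i)] There is no rule that assigns to each normal affine threefold $V$ a non-singular $Y_V$, a proper surjective morphism $Y_V\to V$ and a relatively ample line bundle $L_V$ on $Y_V$, in such a way that $(Y_{V'},L_{V'})$ is isomorphic over $V'$ to the pull-back of $(Y_V,L_V)$ for each \'etale morphism $V'\to V$.
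\item[(ii)] There is no rule that assigns to each normal affine fourfold $V$ a non-zero ideal $\I_V$ with non-singular normalized blow-up, in such a way that $\I_{V'}$ is the pull-back of $\I_V$ for each open immersion $V'\to V$.
\end{itemize}
\end{thm}

Thus, resolution can be made functorial \cite{bm,k,t} and it can be achieved in one step, but not both at once.

Let us describe the obstruction. The space $X$ is a family of cones over plane cubics, which at $t=j$ acquire a node with local equation $uv=(t-j)^j\cdot(\text{unit})$. It is folklore that a smooth elliptic surface with such fibers is not projective over its base, because the fibers have unboundedly many components. This is not enough for our purposes, since the exceptional divisor of a resolution may be singular and may have short fibers. We show that a short fiber forces a multiple of the vanishing cycle into a small ball of $Y$, where it does not link the special fiber. If $Y$ is a manifold, that multiple is then homologous to zero off the special fiber. However, the vanishing cycle has order $j$ there. The ingredients are classical: the monodromy of Kodaira's fibers $I_j$, and the slope of a unit on an annulus, which is familiar from semistable reduction.

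As it happens for the normalization in \cite{abf}, the algebraic statement survives in the limit. The proof is a short consequence of functorial resolution.

\begin{thm}[Resolution as a limit of blow-ups]\label{limit}
Let $X$ be a connected normal complex analytic space of dimension $n\geq2$.
\begin{itemize}
\item[(i)] There exist a resolution $\pi:Y\to X$ and coherent ideals $\I_\ell\subset\an_X$, $\ell\geq1$, such that over each relatively compact open set $Y$ is the normalized blow-up of $\I_\ell$ for all large $\ell$. In addition, there is an effective $\Q$-divisor $D$ on $Y$ such that $-D$ is $\pi$-ample.
\item[(ii)] If $X$ is Stein, this manifold $Y$ has a complete K\"ahler metric.
\item[(iii)] $X$ can be resolved by a sequence of $n-1$ normalized blow-ups.
\end{itemize}
\end{thm}

For the space of Theorem \ref{main} the denominators of $D$ are necessarily unbounded, and (iii) is sharp. We do not know the optimal number of blow-ups if $n\geq4$. Nor do we know whether one always suffices if finite quotient singularities are allowed.

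A rational polarization is enough for Hodge theory, so we obtain the following.

\begin{cor}\label{ic}
Let $X$ be an irreducible reduced complex analytic space of dimension $n$. Let $\rho:Y'\to X$ be a proper, surjective and generically finite map from a connected manifold. Then the intersection complex $\IC_X$ is globally a direct summand of $R\rho_*\Q_{Y'}[n]$.
\end{cor}

\subsection*{Structure of the article}
Section \ref{s2} fixes the terminology and states the known results that we use. In Section \ref{s3} we establish the local obstruction (Proposition \ref{key}). In Section \ref{s4} we deduce from it Theorems \ref{main}, \ref{real} and \ref{local}. Section \ref{s5}, which depends only on Section \ref{s2}, contains the proofs of Theorem \ref{limit} and Corollary \ref{ic}.

\section{Basic facts on projective morphisms and resolutions}\label{s2}

Analytic spaces are Hausdorff and second countable. A point is \emph{singular} if its local ring is not regular. A \emph{resolution} is a proper modification whose source is a manifold. We use freely Remmert's proper mapping theorem. It implies that if $Z\to Z'$ is proper and surjective and $Z'$ is irreducible, then some irreducible component of $Z$ maps onto $Z'$.

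\subsection{Projective morphisms}\label{proj}
Let $\pi:Y\to X$ be proper. A line bundle $L$ on $Y$ is \emph{$\pi$-very ample} if, locally on $X$, its sections define a closed embedding $\pi^{-1}(U)\hookrightarrow U\times\PP^r$. It is \emph{$\pi$-ample} if, locally on $X$, some positive power is $\pi$-very ample. We call $\pi$ \emph{projective} if a $\pi$-ample line bundle exists. No uniformity is required on the power or on $r$.

A $\Q$-divisor is a locally finite sum of prime divisors with rational coefficients. It is $\pi$-ample if, locally on $X$, some positive multiple is a $\pi$-ample Cartier divisor. We recall the following facts \cite[Ch.~II]{n}.
\begin{itemize}
\item[(P1)] $L$ is $\pi$-ample if and only if it is ample on each fiber. In that case, some power is $\pi$-very ample over a neighborhood of any given compact set.
\item[(P2)] Let $\rho:Y'\to Y$ be proper and let $K\subset X$ be compact. If $L$ is $\pi$-ample and $M$ is $\rho$-ample over a neighborhood of $\pi^{-1}(K)$, then $\rho^*L^a\otimes M$ is $(\pi\circ\rho)$-ample over a neighborhood of $K$ for all large $a$.
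\end{itemize}

Let $X$ be normal and let $\I$ be a coherent ideal with non-zero stalks. The \emph{normalized blow-up} $X'$ of $\I$ is the normalization of its blow-up. The ideal $\I\an_{X'}$ is invertible and relatively ample. Conversely:
\begin{itemize}
\item[(P3)] If $Y\to X$ is a proper modification, $Y$ is normal and $\I\an_Y$ is invertible and relatively ample, then $Y=X'$.
\end{itemize}
Indeed, the induced map $Y\to X'$ is finite and bimeromorphic.

\subsection{Functorial resolution}\label{can}
We use Hironaka's theorem in the following form, see \cite[\S13]{bm}, \cite[44--45]{k} and \cite{t,w}. \emph{Each reduced space $X$ has a resolution $\rho:Y\to X$ that, over each relatively compact open set $U$, is given by a finite sequence of blow-ups whose centers lie over $\Sing(X)$. If $U\subset U'$, the sequence over $U$ is obtained by restricting the one over $U'$ and omitting the blow-ups whose centers become empty.}

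\begin{lem}\label{divisor}
For each compact set $K\subset X$ there is an effective divisor $D$, defined on all of $Y$ and lying over $\Sing(X)$, such that $-D$ is $\rho$-ample over a neighborhood of $K$.
\end{lem}
\begin{proof}
Let $U_1\Subset U_2\Subset\cdots$ be open sets that exhaust $X$, with $K\subset U_1$. Each of the finitely many centers over $U_1$ is the restriction of a well-defined center over $U_\ell$ for each $\ell$. The pull-backs of these centers to $Y$ glue to effective divisors $D_1,\ldots,D_k$ on $Y$. By (P2) we can take $D:=\sum a_iD_i$ for suitable positive integers $a_i$.
\end{proof}

\subsection{Cones over a family of cubics}\label{cubics}
The plane cubic $y^2z=(x+z)(x^2-\lambda z^2)$ is non-singular unless $\lambda\in\{0,1\}$, and for these two values it is irreducible with one node. Given a non-constant holomorphic function $q$ on a domain $T\subset\C$, the equation
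$$
y^2z=(x+z)(x^2-q(t)z^2)
$$
defines a surface $E\subset\PP^2\times T$ and a threefold $X_q\subset\C^3\times T$. We denote by $E_t$ the fiber of $E$ over $t$, and we call $\{0\}\times T$ the \emph{axis} of $X_q$.

The singular points of $E$ are isolated. Hence the singular locus of $X_q$, which consists of the axis and a locally finite family of lines, has dimension one. Both spaces are thus connected hypersurfaces that are regular in codimension one, so they are normal and irreducible.

The total space $\widetilde X_q$ of the tautological line bundle over $E$ is normal too. The natural proper map $\beta:\widetilde X_q\to X_q$ sends the zero section, which we identify with $E$, onto the axis, and it is an isomorphism elsewhere.

\section{The local obstruction}\label{s3}

In this section $T=\Delta$ is a disc centered at $0$. We assume that $q$ has a zero of order $N\geq1$ at $0$, and that it omits the values $0$ and $1$ on $\Delta^*:=\Delta\setminus\{0\}$. Denote $E^*:=E\setminus E_0$.

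In the chart $z=1$, the functions
$$
u:=x+\frac{y}{\sqrt{1+x}},\qquad v:=x-\frac{y}{\sqrt{1+x}}
$$
are local coordinates of the plane at the node $P:=[0:0:1]$ of $E_0$. Near $P$ the equation of $E$ is $uv=q(t)$. Given real numbers $0<a<b<N$, consider for small $t\neq0$ the annulus
\begin{equation}\label{annulus}
A_t:=\{uv=q(t),\ |t|^b<|u|<|t|^a\}\subset E_t.
\end{equation}
Both $u$ and $v$ tend to $0$ uniformly on $A_t$ as $t\to0$, so these annuli shrink to $P$.

\begin{prop}[Local obstruction]\label{key}
Let $Y$ be a reduced complex analytic space with a holomorphic map $\tau:Y\to\Delta$. Let $f:Y\dashrightarrow E$ be a meromorphic map over $\Delta$, with graph $\Gamma\subset Y\times E$. Let $S$ be a normal surface and let $(\sigma,\nu):S\to\Gamma$ be holomorphic. Assume that $\nu:S\to E$ is proper, surjective on each component of $S$, and of degree $e$. Let $m$ be the number of irreducible components of $S_0:=\nu^{-1}(E_0)$. If
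$$
N>(m+1)e,
$$
then $Y$ has a singular point in $\sigma(S_0)$. More precisely, there exist $0<a<b<N$ such that $Y$ is singular at $\sigma(s)$ for each limit point $s$ of the sets $\nu^{-1}(A_t)$ as $t\to0$.
\end{prop}

The proof requires three elementary facts. The circles $|u|=r$ in the fibers $E_t$ define a class $\delta\in H_1(E^*,\Z)$.

\begin{lem}\label{torsion}
The class $\delta$ has order $N$.
\end{lem}
\begin{proof}
The circle is the vanishing cycle of the node of an irreducible cubic, so it belongs to a basis $\{\delta,\delta'\}$ of $H_1(E_t,\Z)$. By the Picard--Lefschetz formula the monodromy $\mathsf T$ fixes $\delta$ and maps $\delta'$ to $\delta'\pm N\delta$; this is the case $I_N$ of \cite[Ch.~V]{bhpv}. By the Wang sequence, $H_1(E_t,\Z)/(\mathsf T-1)H_1(E_t,\Z)$ injects into $H_1(E^*,\Z)$.
\end{proof}

\begin{lem}\label{holo}
The map $f$ is holomorphic at each non-singular point of $Y\setminus\tau^{-1}(0)$.
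\end{lem}
\begin{proof}
Over a small disc $\Delta'\subset\Delta^*$ the universal covering of $E$ is $\C\times\Delta'$. On a small ball around the point, $f$ is holomorphic outside an analytic set of codimension at least two. The complement of this set is simply connected, so there $f$ lifts to $\C\times\Delta'$. The lift extends to the ball by Riemann's second extension theorem.
\end{proof}

\begin{lem}\label{winding}
Let $B\subset\C^d$ be a ball and let $H\subset B$ be an analytic hypersurface. Let $g_i\in\an(B)$ be reduced equations of its irreducible components $H_i$. A $1$-cycle of $B\setminus H$ along which each $g_i$ has winding number zero is homologous to zero in $B\setminus H$.
\end{lem}
\begin{proof}
The cycle bounds a $2$-chain in $B$ that meets $H$ transversally at finitely many regular points. Thus, it is homologous to an integral combination of meridians. Two meridians of $H_i$ are homologous because $H_i\setminus\Sing(H)$ is connected. The coefficient of the meridian of $H_i$ is the winding number of $g_i$.
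\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We regard $t$ as a function on $S$, and $u,v$ as functions near $\nu^{-1}(P)$. For small $t\neq0$, the fiber $S_t$ is a compact, possibly disconnected, Riemann surface and $\nu:S_t\to E_t$ is a branched covering of degree $e$. We divide the argument into four steps.

\medskip
\noindent{\bf Step 1.} \emph{Choice of the annuli.} For each irreducible component $C$ of $S_0$ with $\nu(C)=\{P\}$ define
$$
\lambda_C:=\frac{\ord_C(u)}{\ord_C(t)}.
$$
These numbers divide $(0,N)$ into at most $m+1$ intervals, one of which has length at least $N/(m+1)>e$. Choose a closed interval $[a,b]\subset(0,N)$ that contains no $\lambda_C$ and satisfies
\begin{equation}\label{length}
b-a>e.
\end{equation}

Let $\Lambda$ be the set of limit points of the sets $\nu^{-1}(A_t)$ as $t\to0$. As $\nu$ is proper and surjective, $\Lambda$ is a non-empty subset of $\nu^{-1}(P)$. We claim: \emph{$\Lambda$ is finite.}

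The set $\nu^{-1}(P)$ is the union of the curves $C$ above and finitely many points. Let $s\in C$ be a point at which both $S$ and the reduced curve $S_0$ are non-singular, and let $w$ be a local equation of $C$. As $uv=q(t)$, both $u$ and $t$ are units times powers of $w$ near $s$. Therefore $\log|u|/\log|t|$ tends to $\lambda_C\notin[a,b]$ at $s$, so $s\notin\Lambda$. Only finitely many points of $\nu^{-1}(P)$ remain, which proves the claim.

\medskip
\noindent{\bf Step 2.} \emph{A covering of $A_t$ inside a ball.} Fix $s\in\Lambda$ and suppose that $Y$ is non-singular at $p:=\sigma(s)$. Let $B'\Subset B$ be concentric coordinate balls centered at $p$. The function $\tau$ is not identically zero on $B$, because $\tau\circ\sigma=t$. Let $g_i$ be reduced equations of the irreducible components of $H:=B\cap\tau^{-1}(0)$.

Only finitely many $g_i$ vanish somewhere on $B'$. For these, $g_i$ and $\tau/g_i$ are bounded on $B'$. Hence there is $c>1$ such that
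\begin{equation}\label{bounds}
|\tau|/c\leq|g_i|\leq c\quad\text{on }B'.
\end{equation}

Choose pairwise disjoint open neighborhoods of the points of $\Lambda$, in such a way that the neighborhood $G$ of $s$ satisfies $\sigma(G)\subset B'$. For small $t$ their union contains $\nu^{-1}(A_t)$, so $A'_t:=G\cap\nu^{-1}(A_t)$ is open and closed in $\nu^{-1}(A_t)$. As $s\in\Lambda$, it is non-empty for some arbitrarily small values $t\neq0$. For such a value, $\nu:A'_t\to A_t$ is a branched covering of some degree $e'$ with $1\leq e'\leq e$.

Pick a circle $|u|=r$ in $A_t$ that contains no branch value. Let $\gamma$ be its inverse image in $A'_t$, with the induced orientation. Then $\gamma$ is a $1$-cycle and $\nu_*[\gamma]=e'\delta$.

\medskip
\noindent{\bf Step 3.} \emph{If $t$ is small enough, each $g_i$ has winding number zero along $\sigma(\gamma)$.} This is clear if $g_i$ has no zero on $B'$. Otherwise, let $h$ be the norm of $g_i\circ\sigma$ under $A'_t\to A_t$, that is, the product of its values on each fiber, counted with multiplicity. The function $h$ is holomorphic on $A_t$, and \eqref{bounds} gives
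$$
(|t|/c)^{e'}\leq|h|\leq c^{e'}.
$$
The winding number $k$ of $h$ along $|u|=r$ equals that of $g_i$ along $\sigma(\gamma)$. The mean value of $\log|h|$ on the circle $|u|=r'$ is $k\log r'$ plus a constant. Letting $r'$ approach the two ends of $A_t$, we obtain
$$
|k|\,(b-a)\log\frac1{|t|}\leq e'\Big(\log\frac1{|t|}+2\log c\Big).
$$
By \eqref{length}, this forces $|k|<1$ for small $t$, so $k=0$.

\medskip
\noindent{\bf Step 4.} \emph{Conclusion.} By Lemma \ref{winding}, $\sigma_*[\gamma]=0$ in $H_1(B\setminus H,\Z)$. By Lemma \ref{holo}, $f$ is a holomorphic map $B\setminus H\to E^*$. Thus $\Gamma$ is its ordinary graph over $B\setminus H$, and $f\circ\sigma=\nu$ on $\gamma$. Consequently,
$$
e'\delta=\nu_*[\gamma]=f_*\sigma_*[\gamma]=0\quad\text{in }H_1(E^*,\Z).
$$
As $1\leq e'\leq e<N$, this contradicts Lemma \ref{torsion}. Hence $Y$ is singular at $\sigma(s)$, as required.
\end{proof}

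\section{Non-existence of projective resolutions}\label{s4}

\subsection{A surface over the axis}\label{setting}
Let $q$ be a non-constant entire function and let $\Omega\subset X_q$ be a connected open set that meets the axis. Let $T\subset\C$ be a connected component of the intersection of $\Omega$ with the axis, and let $E$ be the family of cubics over $T$.

Let $\pi:Y\to\Omega$ be proper and surjective, with $Y$ reduced and irreducible. Composing $\pi$ with $(x,y,z,t)\mapsto([x:y:z],t)$, we get a meromorphic map $f$ from $Y$ to the family of cubics. As $t$ is holomorphic on $Y$, we may view the graph $\Gamma$ of $f$ inside $Y\times\PP^2$. Define
$$
Z:=\Gamma\cap\big(\pi^{-1}(\{0\}\times T)\times\PP^2\big).
$$

The natural map $Z\to E$ is proper. It is also surjective. Indeed, given $([\xi],t)\in E$, lift the points $(\xi/k,t)\in\Omega$, for $k$ large, to points $y_k\in Y$. Then $(y_k,[\xi])\in\Gamma$, and any accumulation point of this sequence lies in $Z$ over $([\xi],t)$.

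If $L$ is $\pi$-ample, the line bundle $M:=L\boxtimes\an_{\PP^2}(1)$ is ample on the fibers of $Z\to T$.

\begin{lem}\label{surface}
\begin{itemize}
\item[(i)] If $\pi$ is projective, $Z$ contains an irreducible surface that maps onto $E$.
\item[(ii)] If $\pi$ is a modification, there is exactly one such surface. It is the graph of the restriction to $E$ of the meromorphic map $\pi^{-1}\circ\beta$, so it has degree one over $E$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $Z'\subset Z$ be an irreducible analytic subset of minimal dimension among those that map onto $E$, and suppose $\dim Z'>2$. For some $k\geq1$ the direct image of $M^k|_{Z'}$ on $T$ is a non-zero coherent sheaf. By Cartan's Theorem A, $M^k|_{Z'}$ has a non-zero global section. The fibers of $Z'\to E$ are compact and of positive dimension, and $M$ is ample on them, so the section vanishes somewhere on each of them. Thus an irreducible component of its zero set maps onto $E$, against the minimality of $Z'$.

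(ii) In this case $\Gamma$ is also the graph of $\pi^{-1}\circ\beta$. As $\widetilde X_q$ is normal, this map is holomorphic outside a set of codimension at least two, hence at the general point of the divisor $E$.
\end{proof}

Assume that $\pi$ is projective. Let $S$ be the normalization of a surface as in Lemma \ref{surface}, with its maps $\sigma:S\to Y$ and $\nu:S\to E$, and let $e$ be the degree of $\nu$. The map $S\to T$ is proper and flat, so the pull-back of $M$ has the same degree $d$ on all its fibers. This pull-back has positive integral degree on each component of a fiber. Therefore \emph{each fiber of $S\to T$ has at most $d$ irreducible components}.

We apply Proposition \ref{key} over a small disc around a zero $t_0\in T$ of $q$ and obtain:
\begin{equation}\label{ineq}
Y\text{ is non-singular over }(0,0,0,t_0)\quad\Longrightarrow\quad\ord_{t_0}(q)\leq(d+1)e.
\end{equation}
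The numbers $d$ and $e$ do not depend on $t_0$.

\subsection{The complex and the real examples}

\begin{proof}[Proof of Theorem \ref{main}]
The product that defines $q$ converges because $\sum_jj^{-3}<\infty$, and $\ord_j(q)=j$. By \ref{cubics}, $X=X_q$ is normal and irreducible. Replace $Y$ by a reduced irreducible component that maps onto $X$; its singular points are singular points of $Y$. Now \eqref{ineq}, with $\Omega=X$ and $T=\C$, provides a singular point over $(0,0,0,j)$ for each $j>(d+1)e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
By \cite[Prop.~2]{c} the given ideal extends to a coherent ideal on an open neighborhood $\Omega$ of $X_\R$ in $X$, both being invariant under complex conjugation. As $X_\R$ is connected, we may take $\Omega$ connected. Let $\pi:Y\to\Omega$ be the blow-up of the extended ideal. It is a projective modification, and conjugation lifts to $Y$. The fixed part of $Y$ is the blow-up of $X_\R$, and a fixed point is singular for the real space if and only if it is singular for $Y$.

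In \ref{setting} take the component $T$ that contains $\R$. The surface $S^0\subset Z$ of Lemma \ref{surface}(ii) is unique, so it is invariant under conjugation. Fix an integer $j>d+1$ and apply Proposition \ref{key}, with $e=1$, in the coordinate $t-j$.

If $t$ is real, the annulus \eqref{annulus} contains a real point $\xi_t$ of $E$: take $u$ real, so that $v=q(t)/u$, $x$ and $y$ are real too. For $t\neq j$ close to $j$ there is only one point $s_t\in S$ over $\xi_t$, hence only one point of $S^0$. That point is fixed by conjugation, so $\sigma(s_t)$ is a real point of $Y$. If $s$ is a limit point of the $s_t$ as $t\to j$, then $\sigma(s)$ is real, and it is singular by Proposition \ref{key}.
\end{proof}

\begin{remarks}
(i) The space $X\times\C^k$ is not the image of a manifold $Y$ under a projective morphism either. Otherwise, by Sard's theorem, a general fiber of $Y\to\C^k$ would contradict Theorem \ref{main}. In view of Theorem \ref{limit}(iii), \emph{all normal spaces of dimension $n$ have a projective resolution if and only if $n\leq2$}.

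(ii) \emph{Each K\"ahler metric $\omega$ on a resolution $Y$ of $X$ has compact curves of arbitrarily small area.} Indeed, let $S$ be the normalization of the surface of Lemma \ref{surface}(ii). By Proposition \ref{key}, its fiber over $j$ has at least $j-1$ components. Only one of them is not contracted by $\nu$, and no curve is contracted by both $\nu$ and $\sigma$. Thus at least $j-2$ of them map onto compact curves of $Y$, whereas the integral of $\sigma^*\omega$ over a fiber is constant.
\end{remarks}

\subsection{Algebraic varieties}
Consider the normal affine threefolds
$$
V_N:=\{y^2z=(x+z)(x^2-t^Nz^2)\}\subset\mathbb A^4,\qquad N\geq1.
$$
Their coordinate rings are domains, graded by the degree in $x,y,z$. The \emph{order} of a non-zero ideal of such a graded domain is the least degree of a non-zero homogeneous component of one of its elements. It does not change if we invert a non-zero element of degree $0$.

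\begin{prop}[Order of a resolving ideal]\label{order}
Let $\I$ be a non-zero ideal of $V_N$ whose normalized blow-up $Y$ is non-singular. Then the order $\mu$ of $\I$ satisfies $3\mu+4\geq N$.
\end{prop}
\begin{proof}
Generators $f_1,\ldots,f_r$ of $\I$ define a morphism $\phi:Y\to\PP^{r-1}$, and $L:=\I\an_Y=\phi^*\an(1)$ is relatively ample. Let $S$ be the normalization of the surface of Lemma \ref{surface}(ii). The rational map $\phi\circ\sigma\circ\nu^{-1}$ on $E$ is given by the homogeneous components of degree $\mu$ of the $f_i$, which are not all zero. Thus $\sigma^*L$ has degree at most $3\mu$ on a general fiber $S_t\cong E_t$, and $d\leq3\mu+3$. The statement follows from \eqref{ineq} with $e=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
(i) Suppose that such a rule exists and denote by $(Y_N,L_N)$ the pair assigned to $V_N$. The set $V_N^*:=V_N\cap\{t\neq0\}$ is open in $V_N$, and $t\mapsto t^N$ induces an \'etale map $V_N^*\to V_1$. Hence the restriction of $(Y_N,L_N)$ over $V_N^*$ is isomorphic to the pull-back of $(Y_1,L_1)$.

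Let $X$ and $q$ be as in Theorem \ref{main}. Over $X\cap\{q\neq0\}$ consider the pull-back of $(Y_1,L_1)$ under $(x,y,z,t)\mapsto(x,y,z,q(t))$. Choose pairwise disjoint discs around the zeros of $q$. On the disc around a zero of order $N$, choose a coordinate $t'$ such that $q=t'^N$. It identifies the part of $X$ over this disc with an open subset of $V_N$, over which we consider $(Y_N,L_N)$.

By the first paragraph these pairs are isomorphic over the punctured discs, and there are no triple overlaps. They glue to a surjective projective morphism $Y\to X$, and $Y$ is non-singular over all the discs. This contradicts Theorem \ref{main}.

(ii) Suppose that such a rule exists and consider
$$
W_N:=\{y^2z=(x+z)(x^2-t^Nwz^2)\}\subset\mathbb A^5.
$$
The singular locus of this hypersurface has dimension two, so it is a normal fourfold. The map
$$
(x,y,z,t,w)\mapsto\big((x,y,z,t^Nw),t\big)
$$
is an isomorphism from $W_N\cap\{t\neq0\}$ onto $V_1\times(\mathbb A^1\setminus\{0\})$ that preserves the grading. Consequently, the order $\mu$ of $\I_{W_N}$ does not depend on $N$.

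Let $Y$ be the normalized blow-up of $\I_{W_N}$. For a general $c\in\C^*$, the slice $W_N\cap\{w=c\}$ is isomorphic to $V_N$, the restriction $\I$ of $\I_{W_N}$ to it has order $\mu$, and $Y\cap\{w=c\}$ is non-singular. One component of the latter is birational to the slice, and by (P3) it is the normalized blow-up of $\I$. Proposition \ref{order} gives $N\leq3\mu+4$ for each $N$, which is absurd.
\end{proof}

\section{Resolution as a limit of blow-ups}\label{s5}

\subsection{Construction of the resolutions}
The next lemma enlarges the set over which a blow-up is non-singular, at the price of replacing its polarization by a power.

\begin{lem}\label{step}
Let $X$ be connected and normal, let $\I$ be a non-zero coherent ideal and let $\sigma:X'\to X$ be its normalized blow-up. Denote $W:=X\setminus\sigma(\Sing(X'))$ and let $K\subset X$ be compact. There exist a non-zero coherent ideal $\I'$, with normalized blow-up $X''$, and an integer $k\geq1$ such that:
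\begin{itemize}
\item[(i)] $X''$ is non-singular over $K$;
\item[(ii)] over $W$ we have $X''=X'$ and $\I'\an_{X'}=\I^k\an_{X'}$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\rho:Y\to X'$ be the resolution of \ref{can}. Let $D$ be the divisor provided by Lemma \ref{divisor} for the compact set $\sigma^{-1}(K)$. By (P1) and (P2) there are $k,b\geq1$ such that the invertible ideal
$$
M:=\I^k\an_Y(-bD)
$$
is very ample over a neighborhood $U$ of $K$. Define $\I':=(\sigma\circ\rho)_*M$. It is coherent by Grauert's theorem, and it is an ideal of $\an_X$ because $X$ is normal.

Over $U$ we have $\I'\an_Y=M$, so $X''=Y$ there by (P3). Over $W$ the map $\rho$ is an isomorphism and $D=0$. Thus $\I^k\subset\I'=\sigma_*(\I^k\an_{X'})$ on $W$, which implies $\I'\an_{X'}=\I^k\an_{X'}$. By (P3), $X''=X'$ over $W$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
(i) Let $\{K_\ell\}_{\ell\geq1}$ be an exhaustion of $X$ by compact sets. Starting from $\I_0:=\an_X$, apply Lemma \ref{step} repeatedly. We get ideals $\I_\ell$, normalized blow-ups $Y_\ell$ that are non-singular over $K_\ell$, and integers $k_\ell$. Write $\I_\ell\an_{Y_\ell}=\an_{Y_\ell}(-D_\ell)$. For $\ell\geq1$ we have
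$$
Y_{\ell+1}=Y_\ell\quad\text{and}\quad D_{\ell+1}=k_{\ell+1}D_\ell\qquad\text{over }\Int(K_\ell).
$$
Therefore the restrictions of the spaces $Y_\ell$ over the sets $\Int(K_\ell)$ glue to a resolution $\pi:Y\to X$. The $\Q$-divisors $D_\ell/(k_1\cdots k_\ell)$ glue to an effective $\Q$-divisor $D$, and $-D$ is $\pi$-ample because each $-D_\ell$ is relatively ample.

(ii) Choose a locally finite open covering $\{U_\alpha\}$ of $X$ with the following property. For some integer $m_\alpha\geq1$ the divisor $m_\alpha D$ is integral over $U_\alpha$, and $\an_Y(-m_\alpha D)$ is generated there by finitely many functions $g_{\alpha i}$ that define an embedding into $U_\alpha\times\PP^{r_\alpha}$. Set
$$
\varphi_\alpha:=\frac1{m_\alpha}\log\sum_i|g_{\alpha i}|^2.
$$
The differences $\varphi_\alpha-\varphi_{\alpha'}$ and the forms $dd^c\varphi_\alpha$ extend smoothly across $D$, and the latter are positive on $\ker d\pi$.

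Let $\{\chi_\alpha\}$ be a smooth partition of unity subordinate to the covering. The form $\theta:=dd^c\sum_\alpha(\chi_\alpha\circ\pi)\varphi_\alpha$ extends to a smooth closed form on $Y$. On $\ker d\pi$ the differentials and the Levi forms of the functions $\chi_\alpha\circ\pi$ vanish. Hence $\theta$ coincides there with $\sum_\alpha(\chi_\alpha\circ\pi)\,dd^c\varphi_\alpha$, which is positive.

Let $\psi\geq0$ be the pull-back of a smooth strictly plurisubharmonic exhaustion of $X$. The form $dd^c\psi$ is semipositive with kernel $\ker d\pi$, so on each compact set $\theta+c\,dd^c\psi>0$ for large $c$. Choose a smooth function $\chi$ with $\chi''\geq1$ such that $\theta+\chi'(\psi)\,dd^c\psi>0$ on $Y$. Then $\omega:=\theta+dd^c(\chi\circ\psi)$ is a K\"ahler form and $\omega\geq d\psi\wedge d^c\psi$. The exhaustion $\psi$ has bounded gradient, so $\omega$ is complete.

(iii) As $\dim\Sing(X)\leq n-2$, it is enough to prove the following: \emph{if $\sigma:X'\to X$ is a proper modification with $X'$ normal and singular, then one normalized blow-up of $X'$ lowers the dimension of $\Sigma:=\sigma(\Sing(X'))$.}

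Let $\Sigma_i$ be the irreducible components of $\Sigma$ and pick $x_i\in\Sigma_i$ outside the other components. Let $\rho:Y\to X'$ be the resolution of \ref{can}. By Lemma \ref{divisor} and (P1), there are effective divisors $D_i$ lying over $\Sing(X')$ such that $-D_i$ is $\rho$-very ample over a neighborhood of $\sigma^{-1}(x_i)$. We may discard the components of $D_i$ that do not meet the fiber over $x_i$. Each remaining component has as image in $X$ an irreducible subset of $\Sigma$ through $x_i$, so it lies over $\Sigma_i$.

The ideal $\J_i:=\rho_*\an_Y(-D_i)$ is trivial outside $\Sing(X')\cap\sigma^{-1}(\Sigma_i)$. Thus the product $\J:=\prod_i\J_i$ is locally finite. Its normalized blow-up is an isomorphism over $\Reg(X')$, and by (P3) it coincides with $Y$ over a neighborhood of each $x_i$. The image in $X$ of its singular locus is an analytic subset of $\Sigma$ that contains no $x_i$, so it has smaller dimension.
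\end{proof}

If $X$ is only reduced, we can apply the construction to each connected component of its normalization, which is Stein whenever $X$ is. Hence each reduced space has a resolution with a relatively ample $\Q$-divisor, and each reduced Stein space has a complete K\"ahler resolution.

\subsection{The intersection complex}
We use two known results.

The first is Saito's theorem \cite[Thm.~5.3.1]{s}. Let $\pi:Y\to X$ be projective, with $Y$ a connected manifold of dimension $n$, and let $\eta$ be the class of a $\pi$-ample line bundle. Denote by $\mathcal P^i$ the perverse cohomology sheaves of $R\pi_*\Q_Y[n]$. Then $\eta^i:\mathcal P^{-i}\to\mathcal P^i$ is an isomorphism for each $i\geq0$, and each $\mathcal P^i$ is locally a direct sum of intersection complexes.

The second is Deligne's criterion \cite{d}. If a class $\eta\in H^2(Y,\Q)$ induces such isomorphisms, then $R\pi_*\Q_Y[n]\cong\bigoplus_i\mathcal P^i[-i]$.

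\begin{proof}[Proof of Corollary \ref{ic}]
Let $\pi:Y\to X$ be a resolution with a $\pi$-ample $\Q$-divisor, and let $\eta\in H^2(Y,\Q)$ be its class. Saito's theorem applies over each relatively compact open subset of $X$. Being an isomorphism is a local property, so Deligne's criterion applies over all of $X$, and $\mathcal P^0$ is a direct summand of $R\pi_*\Q_Y[n]$.

Locally, $\mathcal P^0$ is the direct sum of $\IC_X$ and a perverse sheaf with nowhere dense support. There are no non-zero morphisms between these two summands, so the local decompositions are unique and they glue. Thus $\IC_X$ is a direct summand of $R\pi_*\Q_Y[n]$.

Let $Y''$ be a resolution of the component of $Y\times_XY'$ that dominates $X$. Pull-back to $Y''$ followed by the Gysin map provides morphisms
$$
R\pi_*\Q_Y[n]\to R\rho_*\Q_{Y'}[n]\to R\pi_*\Q_Y[n].
$$
Over a dense Zariski open subset of $X$, their composition is multiplication by $\deg\rho$. An endomorphism of $\IC_X$ is determined by its restriction to such a set. Hence the induced composition $\IC_X\to R\rho_*\Q_{Y'}[n]\to\IC_X$ is $\deg\rho$ times the identity, as required.
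\end{proof}

\end{document}
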